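# Shocks in the large scale energy landscape of a pinned interface: non-perturbative results

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero temperature effective potential of a one-component elastic manifold in a Gaussian pinning potential, in any dimension $D$ and at any strength of the disorder. We give an exact representation of its shocks as a sum over loop-erased random walks. From it we prove that the force correlation has a linear cusp, uniformly in the volume, with slope at least a constant divided by the one-loop integral. For $D\ge4$ we also determine the distribution of shock sizes up to logarithmic factors: its exponent is $\tau=3/2$ and its cutoff is $m^{-4}$, where $m$ is the confining mass.

## 1. Introduction

A domain wall pinned by impurities responds to a slowly varying field by jumps between competing ground states. These jumps govern the effective potential felt by its long wavelength modes, and they are invisible in perturbation theory.

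Balents, Bouchaud and Mézard [1] proposed that this potential consists of parabolic wells separated by shocks of many sizes, and that the shocks produce a linear cusp in the force correlation. They relied on two methods. The functional renormalisation group (FRG) [2] is an expansion in $\epsilon=4-D$. The replica method [3] is controlled when the number $N$ of components is infinite. The two were later matched in detail at $N=\infty$ [4]. For finite $N$, the force correlation was defined as an observable [5], and its cusp was measured numerically [6]. Le Doussal and Wiese [7] then computed the distribution of shock sizes from the FRG, and predicted the exponent $\tau=3/2$ for $D\ge4$.

Rigorous work has concentrated on other quantities: free energies, replica symmetry breaking and wandering as $N\to\infty$ [8], and height and energy fluctuations at finite $N$ [9]. For $D\ge2$ and finite $N$ we know of no proof of the cusp in the thermodynamic limit, nor of the value of $\tau$.

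Our aim is to give such proofs for $N=1$. The main tool is an identity showing that a shock, sampled according to its size, is built along a loop-erased random walk. Loop-erased walks have appeared before in the depinning of periodic media, through sandpile models and field theory [10, 11]. Here they appear in the statics, and no periodicity is assumed. The construction is analogous to the spine decomposition of a size-biased branching process [12].

We work on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^D$, $L\ge3$, with
$$
\mathcal H(u;w)=\frac12\sum_{\langle xy\rangle}(u_x-u_y)^2+\sum_x\Big[\frac{m^2}{2}(u_x-w)^2+V_x(u_x)\Big],\qquad 0<m\le\tfrac12 . \tag{1}
$$
The $V_x$ are independent centred stationary Gaussian processes on $\mathbb R$, with a common smooth, non-constant covariance $R_0$. The choice in [1] is $R_0(u)=We^{-u^2/2}$, in suitable units. Positive constants $c,C$ depend only on $D$ and $R_0$.

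Let $u(w)$ be the ground state and $\hat V(w)$ its energy. The effective force and its correlation are
$$
\hat V'(w)=m^2\sum_x(w-u_x(w)),\qquad \Delta(w)=L^{-D}\,\mathrm{Cov}\big(\hat V'(w),\hat V'(0)\big). \tag{2}
$$
A shock is a jump $S(w)=u(w+0)-u(w-0)$, and its size is $|S|=\sum_xS_x$. Let $\rho(s)$ be the mean number of shocks with $|S|>s$, per site and per unit of $w$. The exponent $\tau$ is defined by $\rho(s)\sim s^{1-\tau}$.

Our results involve three quantities. The first comes from a single site. Let $\mathcal A_x$ be the closed set where $V_x(u)+(2D+1)u^2/2$ touches its convex envelope, and put
$$
\beta_x=\min\big(\{1\}\cup(\mathcal A_x\cap[0,\infty))\big),\quad
\alpha_x=\max\big(\{-1\}\cup(\mathcal A_x\cap(-\infty,0])\big),\quad
\kappa=\mathbb E(\beta_x-\alpha_x). \tag{3}
$$
With positive probability $V_x''(0)<-(2D+1)$, in which case $0\notin\mathcal A_x$. Thus $\kappa>0$, however weak the disorder. It does not depend on $m$ or $L$.

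The second is the one-loop integral $I=\sum_zg(0,z)^2$, where $g=(-\nabla^2+m^2)^{-1}$. The third is a height scale $h$. For $mL\ge1$:

| | $D\le3$ | $D=4$ | $D\ge5$ |
|---|---|---|---|
| order of $I$ | $m^{D-4}$ | $\log(1/m)$ | $1$ |
| definition of $h$ | $m^{(D-4)/4}$ | $\log(1/m)$ | $1$ |

**Theorem 1.** *For all $D\ge1$ and all $L$, $m$, $w$,*
$$
\Delta(0)-\Delta(w)\ \ge\ \frac{|w|\,(\kappa-|w|)}{32\,I}. \tag{4}
$$
*If $mL\ge1$ and $|w|\le1$, then also*
$$
\Delta(0)-\Delta(w)\ \le\ C\,h\,\big(\log\tfrac1m\big)^{1/4}\,m^{\max(4-D,0)}\,|w|. \tag{5}
$$

**Theorem 2.** *Let $D\ge4$, and let $L$ be large enough, depending on $m$. Put $\ell_*=\log s$ if $D\ge5$, and $\ell_*=\log(1/m)$ if $D=4$. For $2\le s\le c\,m^{-4}(\log\frac1m)^{-20}$,*
$$
c\,\ell_*^{-12}\,\frac{m^2}{\sqrt s}\ \le\ \rho(s)\ \le\ C\,\ell_*^{10}\,\frac{m^2}{\sqrt s}. \tag{6}
$$

Section 2 derives the representation. Sections 3 and 4 prove the theorems, using estimates collected in two appendices.

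## 2. Shocks and loop-erased walks

### 2.1 Ground states in a subdomain

Let $A=-\nabla^2+m^2$, with diagonal entries $d=2D+m^2$. For $\Omega\subset\Lambda$, let $A_\Omega$ be the corresponding submatrix and $g_\Omega=A_\Omega^{-1}$. For a force $f\in\mathbb R^\Omega$ consider
$$
\mathcal H_\Omega(u;f)=\tfrac12u\cdot A_\Omega u-f\cdot u+\sum_{z\in\Omega}V_z(u_z). \tag{7}
$$
Up to a constant, (1) is the case $\Omega=\Lambda$, $f=m^2w\mathbf 1$. The $V_z$ are almost surely smooth and grow sublinearly, so minimisers exist. We use five properties.

*Order* [13]. For $f\le f'$,
$$
\mathcal H_\Omega(u\wedge u';f)+\mathcal H_\Omega(u\vee u';f')\le \mathcal H_\Omega(u;f)+\mathcal H_\Omega(u';f')-(f'-f)\cdot(u-u')_+ .
$$
If $u,u'$ are minimisers for $f,f'$, then so are $u\wedge u'$ and $u\vee u'$, and $u_z\le u'_z$ wherever $f_z<f'_z$. Hence there are a lowest and a highest minimiser, $u^-_\Omega(f)$ and $u^+_\Omega(f)$. Both are nondecreasing in $f$. The first is continuous from below and the second from above.

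Suppose in addition that $\Omega=\Lambda$ and $f\ne f'$. The ordered minimisers $u\wedge u'\le u$ then agree at some site. Force balance makes them agree at its neighbours, and so everywhere. Thus $u\le u'$. On the torus, the jump along any line $t\mapsto te$, with $e\ge0$ and $e\ne0$, is therefore $S=u^+-u^-$.

*Pinning.* Fixing the heights $b$ on $\gamma\subset\Omega$ exerts the force $(Jb)_z=\sum_{v\in\gamma,\,v\sim z}b_v$ on the other sites. Hence
$$
u^\pm_\Omega(f)=u^\pm_{\Omega\setminus\gamma}(f+Jb)\ \text{ off }\gamma,\qquad b=u^\pm_\Omega(f)|_\gamma . \tag{8}
$$

*Allowed heights.* In any minimiser, $u_z$ minimises $V_z(b)+db^2/2$ plus a linear function of $b$. As $d\le2D+1$, it follows that $u_z\in\mathcal A_z$.

*Tilt symmetry* [14]. Define $(\theta_fV)_z=V_z(\cdot+(g_\Omega f)_z)$ for $z\in\Omega$, leaving the other sites unchanged. Then $\theta_fV$ has the law of $V$, and
$$
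u^\pm_\Omega(f+f';V)=g_\Omega f+u^\pm_\Omega(f';\theta_fV). \tag{9}
$$

*Fluctuations.* Appendix A shows that all moments of $u^\pm_\Omega(f)$ are finite, and that for $mL\ge1$, uniformly in $\Omega$, $f$ and $z$,
$$
\mathbb P\big(|u^\pm_{\Omega,z}(f)-(g_\Omega f)_z|>th\big)\le2e^{-ct^4}. \tag{10}
$$

By (9), adding a deterministic force $e$ changes the mean height by exactly $g_\Omega e$. Averaging $u^+_z(f)\le u^-_z(f+t\delta_z)$ and letting $t\downarrow0$ shows that $u^+(f)=u^-(f)$ almost surely, for each fixed $f$.

### 2.2 The representation

Give a nearest neighbour walk of $n$ steps the weight $d^{-n-1}$. Then $g_\Omega(y,x)$ is the total weight of the walks from $y$ to $x$ in $\Omega$. Let $\gamma=(\gamma_0,\dots,\gamma_n)$ be a self-avoiding path, and let $|\gamma|=n+1$. A walk with loop erasure $\gamma$ consists of the steps of $\gamma$ and of one closed walk at each $\gamma_j$, contained in $\Omega_j=\Omega\setminus\{\gamma_0,\dots,\gamma_{j-1}\}$ [15]. These walks therefore have total weight
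$$
q_\Omega(\gamma)=\prod_jg_{\Omega_j}(\gamma_j,\gamma_j). \tag{11}
$$

Write $q=q_\Lambda$. On the paths with a given first site, $m^2q$ is a probability. It is the law of the loop erasure of the *killed walk*, a simple random walk which survives each step with probability $\lambda=2D/d$. By translation invariance, $m^2q$ is also a probability on the paths with a given last site.

Let $H_\gamma(z)$ be the probability that the killed walk from $z$ visits $\gamma$. Then
$$
g_{\Lambda\setminus\gamma}J\mathbf 1=H_\gamma,\qquad m^2g_{\Lambda\setminus\gamma}\mathbf 1=1-H_\gamma\quad\text{off }\gamma;\qquad H_\gamma(z)\le d\sum_{v\in\gamma}g(z,v). \tag{12}
$$

We now describe the disorder seen by the interface while the site $x$ moves. For $e\ge0$ and a functional $\Phi\ge0$ of the disorder, set
$$
M^\Omega_{x,e}(\Phi)=\mathbb E\int_{(0,1]}\Phi(\theta_{te}V)\,du^+_{\Omega,x}(te). \tag{13}
$$
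This Stieltjes integral includes both jumps and continuous motion. By (9), the same expression on an interval of length $a$ equals $aM^\Omega_{x,e}(\Phi)$. Hence, for $\Psi\ge0$,
$$
\mathbb E\int_{\mathbb R}\Psi(t,\theta_{te}V)\,du^+_{\Omega,x}(te)=\int_{\mathbb R}M^\Omega_{x,e}\big(\Psi(t,\cdot)\big)\,dt. \tag{14}
$$

**Proposition 3.** *For each self-avoiding path $\gamma$ in $\Omega$ there is a force $F_\gamma=F_\gamma(V)$, supported on $\gamma$, such that*
$$
u^-_\Omega(F_\gamma)\le0\le u^+_\Omega(F_\gamma)\quad\text{on }\gamma, \tag{15}
$$
*and such that, for all $x\in\Omega$, $e\ge0$ and $\Phi\ge0$,*
$$
M^\Omega_{x,e}(\Phi)=\sum_ye_y\sum_{\gamma:\,y\to x}q_\Omega(\gamma)\ \mathbb E\,\Phi(\theta_{F_\gamma}V). \tag{16}
$$

On the right side the disorder has its original law. All the bias due to observing a shock is carried by forces acting on the path.

*Proof. Step 1: linearity in $e$.* Fix $V$, and let $\Theta$ be smooth and compactly supported on $\mathbb R^\Omega$. Integration by parts in $t$ gives
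$$
\int df\int_{(0,1]}\Theta(f+te)\,du^+_x(f+te)=-\int u^+_x(f)\;e\cdot\nabla\Theta(f)\,df .
$$
The left side defines a Radon measure, which is therefore linear in $e$. Apply this measure to $\Theta(f)=\mathbf 1_{[0,1]^\Omega}(f)\,\Phi(\theta_fV)$ and average over $V$. By (9) and (14) the result is $M^\Omega_{x,e}(\Phi)$. It is thus enough to treat $e=\delta_y$.

*Step 2: removing one site.* Let $\Omega'=\Omega\setminus\{y\}$. Define
$$
\sigma(b;V)=\inf\{t:\ u^+_{\Omega,y}(t\delta_y)\ge b\},
$$
the force at which the site $y$ crosses the height $b$. It is finite. Put $U(b)=u^+_{\Omega',x}(bJ\delta_y)$ if $x\ne y$, and $U(b)=b$ if $x=y$.

By (8), $u^+_{\Omega,x}(t\delta_y)=U(u^+_{\Omega,y}(t\delta_y))$. By right continuity, $b\le u^+_{\Omega,y}(t\delta_y)$ if and only if $\sigma(b)\le t$. So $du^+_{\Omega,x}(t\delta_y)$ is the image of $dU(b)$ under $\sigma$.

Let $g_y=g_\Omega(y,y)$ and $V^b=\theta_{b\delta_y/g_y}V$. Define $\mathcal TV=\theta_{\sigma(0;V)\delta_y}V$. By (9),
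$$
\sigma(b;V)=b/g_y+\sigma(0;V^b),\qquad \theta_{\sigma(b;V)\delta_y}V=\mathcal TV^b .
$$
Consequently
$$
M^\Omega_{x,\delta_y}(\Phi)=\mathbb E\int\mathbf 1\{0<b/g_y+\sigma(0;V^b)\le1\}\ \Phi(\mathcal TV^b)\,dU(b).
$$

The function $g_\Omega(\cdot,y)/g_y$ equals $1$ at $y$ and equals $g_{\Omega'}J\delta_y$ on $\Omega'$. Thus $V^b$ is obtained by translating $V_y$ by $b$ and tilting the system $\Omega'$ by the force $bJ\delta_y$. The translation of $V_y$ may be dropped, because $V_y$ is stationary and independent of $U$ and of the other potentials.

We now apply (14) in $\Omega'$ if $x\ne y$, and Fubini's theorem if $x=y$. For fixed disorder the indicator has integral $g_y$ over $b$. We obtain
$$
M^\Omega_{x,\delta_y}(\Phi)=g_y\,M^{\Omega'}_{x,J\delta_y}(\Phi\circ\mathcal T)\quad(x\ne y),\qquad M^\Omega_{y,\delta_y}(\Phi)=g_y\,\mathbb E\,\Phi(\mathcal TV). \tag{17}
$$

*Step 3: induction on $|\Omega|$.* Let $\gamma$ start at $y$, and let $\gamma'$ be the rest of the path, viewed in $\Omega'$. Put $\varphi=g_{\Omega'}F_{\gamma'}$, extended by zero, with $F_{\gamma'}=0$ if $\gamma'$ is empty. With $V'=V(\cdot+\varphi)$, define
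$$
F_\gamma=A_\Omega\varphi+\sigma(0;V')\,\delta_y .
$$
This force is supported on $\gamma$, and $\theta_{F_\gamma}V=\mathcal TV'$. Now (17), Step 1 and (11) give (16).

By (9), $u^\pm_\Omega(F_\gamma;V)=\varphi+u^\pm_\Omega(\sigma(0;V')\delta_y;V')$. Since $\varphi_y=0$, the definition of $\sigma$ and one-sided continuity give (15) at $y$. By (8) and monotonicity, on $\Omega'$ we then have
$$
u^+_\Omega(F_\gamma;V)\ \ge\ \varphi+u^+_{\Omega'}(0;V')=u^+_{\Omega'}(F_{\gamma'};V).
$$
The right side is nonnegative on $\gamma'$ by induction. The same argument applies to $u^-$. ∎

### 2.3 Finite displacements

For $e\ge0$ let $Y=u^+_\Omega(f+e)-u^-_\Omega(f)$. Its law does not depend on $f$. For $f=0$ we have $Y_x=\int_{(0,1]}du^+_x(te)$ almost surely. Express $Y$ in terms of $\theta_{te}V$ by (9), and apply (14) and (16). For any function $\Phi\ge0$ of $Y$, this gives
$$
\mathbb E\,[Y_x\Phi(Y)]=\sum_ye_y\sum_{\gamma:\,y\to x}q_\Omega(\gamma)\int_0^1\mathbb E\,\Phi(Y^{\gamma,t})\,dt, \tag{18}
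$$
where
$$
Y^{\gamma,t}=u^+_\Omega(F_\gamma+(1-t)e)-u^-_\Omega(F_\gamma-te).
$$

We can eliminate the complicated force $F_\gamma$ by comparison. For heights $b,b'$ on $\gamma$, define $Y[b,b']=b'-b$ on $\gamma$, and
$$
Y[b,b']=u^+_{\Omega\setminus\gamma}((1-t)e+Jb')-u^-_{\Omega\setminus\gamma}(-te+Jb)\quad\text{off }\gamma .
$$
By (15), on $\gamma$ the upper state in $Y^{\gamma,t}$ is nonnegative and the lower state is nonpositive. Both have allowed heights. So on $\gamma$ the upper state is at least $\beta$, and the lower state is at most $\alpha$. From (8) and monotonicity,
$$
Y^{\gamma,t}\ge Y[\alpha,\beta],\qquad\text{and}\qquad Y^{\gamma,t}\le Y[-K,K]\ \text{ whenever }\ \max_\gamma Y^{\gamma,t}\le K . \tag{19}
$$
With $\Omega=\Lambda$ and $e=0$, these inequalities apply to the jump $S^\gamma=u^+(F_\gamma)-u^-(F_\gamma)$.

The heights $\alpha,\beta$ depend only on the disorder on $\gamma$, so they are independent of the system $\Omega\setminus\gamma$. Tilt symmetry therefore gives the means of both bounds in (19) exactly.

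## 3. The cusp of the force correlation

The function $\Delta$ is even, so take $w>0$. Let $\Omega=\Lambda$ and $e=m^2w\mathbf 1$. Then $\mathbb EY_z=w$, and
$$
\Delta(0)-\Delta(w)=\frac{m^4}{2}\sum_z\big(\mathbb E\,Y_0Y_z-w^2\big)\ \ge\ 0. \tag{20}
$$
Write $\langle\cdot\rangle$ for the average with weight $m^2q$ over paths ending at $0$, and put $\mathcal V=\langle\sum_zH_\gamma(z)\rangle$.

**Lower bound.** Condition on the disorder on $\gamma$ and use (12). This gives
$$
\mathbb EY_z[\alpha,\beta]=w(1-H_\gamma(z))+\kappa H_\gamma(z).
$$
Now (18) with $\Phi(Y)=Y_z$, together with (19) and (20), yields
$$
\Delta(0)-\Delta(w)\ \ge\ \tfrac12m^4\,\mathcal V\;w(\kappa-w). \tag{21}
$$

To estimate $\mathcal V$, take independent killed walks $\omega$ from $0$ and $\omega'$ from $z$. By translation invariance, $\mathcal V$ is the sum over $z$ of the probability that $\omega'$ meets the loop erasure of $\omega$. Let $N_z$ count the pairs $(i,j)$ with $\omega_i=\omega'_j$. Then $\sum_z\mathbb EN_z=d^2m^{-4}$, and
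$$
\sum_z\mathbb EN_z^2\le d^4\sum_{z,v,v'}[g(0,v)+g(0,v')]\,[g(z,v)+g(z,v')]\,g(v,v')^2=\frac{4d^4I}{m^4}.
$$

We use an argument of Lyons, Peres and Schramm [16]. Given the two walks up to a meeting $\omega_i=\omega'_j$, their continuations are exchangeable. Consider the first site along the loop erasure of $\omega[0,i]$ that is visited by either continuation, counting their common starting point. With probability at least $1/2$ it is visited by the continuation of $\omega'$. We then call $(i,j)$ good. This site remains on the final loop erasure of $\omega$, so a good pair implies the required intersection.

The number of good pairs is at most $N_z$, and its mean is at least $\mathbb EN_z/2$. By the Cauchy–Schwarz inequality,
$$
\mathcal V\ \ge\ \frac{\big(\frac12\sum_z\mathbb EN_z\big)^2}{\sum_z\mathbb EN_z^2}\ \ge\ \frac1{16\,m^4I}.
$$
With (21) this proves (4) for $w\le\kappa$. For $w>\kappa$, (4) follows from (20).

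**Upper bound.** We have $\mathcal V\le\sum_z\mathbb EN_z=d^2m^{-4}$. Also, the two walks can meet only if $|z|$ is at most the sum of their radii, and this sum has $D$-th moment at most $Cm^{-D}$. Hence
$$
\mathcal V\le Cm^{-\min(D,4)}. \tag{22}
$$

Let $0<w\le1$, and define
$$
K(z,r)=C_0h\,[\log(m^{-1}+|z|+r)]^{1/4}.
$$
Let $\mathcal G_z$ be the event that $Y_v\le K(z,|v|)$ for all $v$.

Place $\lceil1/w\rceil$ consecutive intervals of length $w$ in $[0,2]$. The displacement over each has the law of $Y$, and their sum is at most $\bar Y=u(2)-u(0)$. Therefore
$$
\mathbb E[Y_0Y_z;\mathcal G_z^c]\le w\,\mathbb E\big[\bar Y_0\bar Y_z;\ \bar Y_v>K(z,|v|)\text{ for some }v\big]\le\frac{Cwh^2}{(m^{-1}+|z|)^{D+2}} .
$$
The last step uses (10), a union bound and Hölder's inequality, with $C_0$ large. The sum over $z$ is at most $Cw$.

On $\mathcal G_z$ we use (18) and the second inequality of (19), with $K=K(z,|\gamma|)$. By (12), $\mathbb EY_z[-K,K]\le w+2KH_\gamma(z)$. Thus
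$$
\sum_z(\mathbb E\,Y_0Y_z-w^2)\le Cw+2w\,\Big\langle\sum_zK(z,|\gamma|)H_\gamma(z)\Big\rangle .
$$

The last average again concerns two killed walks that meet. If $n$ is their total number of steps, then $|z|,|\gamma|\le n+1$. The variable $n$ has an exponential tail on the scale $m^{-2}$, so the event $n>m^{-3}$ contributes at most $Ch$. The rest contributes at most $Ch(\log\frac1m)^{1/4}\mathcal V$. With (20) and (22) this proves (5), and completes the proof of Theorem 1. ∎

## 4. The distribution of shock sizes

In this section $D\ge4$ and $L$ is large. A shock contributes $|S|$ to the total displacement. By (16) with $e=m^2\mathbf 1$ and translation invariance,
$$
\rho(s)=m^2\sum_{\gamma\text{ from }0}q(\gamma)\ \mathbb E\,\frac{\mathbf 1\{|S^\gamma|>s\}}{|S^\gamma|}. \tag{23}
$$
Bounds on the mean of $S^\gamma$ are no longer enough. We need to show that a long path rarely carries a small shock. We do so by applying the representation a second time, to the system outside $\gamma$.

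### 4.1 A lower tail estimate

Let $Y$ be as in Section 2.3, let $\psi\ge0$ be a function on $\Omega$, and put $Z=\psi\cdot Y$. Let $\mathcal S$ be a family of self-avoiding paths contained in a set $B\subset\Omega$. Define
$$
\mu=\sum_{\eta\in\mathcal S}e_{\mathrm{start}(\eta)}\,q_\Omega(\eta)\,\psi_{\mathrm{end}(\eta)}.
$$
Given $K>0$, let $p$ be the supremum over $t\in[0,1]$ of the probability that $|u^+_\Omega((1-t)e)|$ or $|u^-_\Omega(-te)|$ exceeds $K$ somewhere on $B$. Let $\varepsilon=\mathbb E[Z;\max_BY>K]$.

**Lemma 4.** *If $\mu\ge2a>0$, then*
$$
\mathbb P(Z\le a/2)\ \le\ \frac{16K}{a}\max_{\eta\in\mathcal S}\psi\cdot H_\eta+4p+\frac{2\varepsilon}{a}. \tag{24}
$$

*Proof.* Let $\Phi(Y)=(1-\psi\cdot Y/a)_+$. Fix $\eta\in\mathcal S$ and $t$. The field $\tilde Y=u^+_\Omega((1-t)e)-u^-_\Omega(-te)$ has the law of $Y$. Outside an event of probability at most $p$, (8) gives $\tilde Y\ge Y[K,-K]$, where the brackets refer to the path $\eta$. If in addition $\max_BY^{\eta,t}\le K$, then (19) gives
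$$
Y^{\eta,t}\le\tilde Y+\big(Y[-K,K]-Y[K,-K]\big).
$$
The term in parentheses is nonnegative, and its mean is at most $4KH_\eta$. Put $\delta=4K\max_\eta\psi\cdot H_\eta/a$. Since $0\le\Phi\le1$,
$$
\mathbb E\Phi(Y^{\eta,t})\ge\mathbb E\Phi(Y)-\delta-p-\mathbb P\big(\max_BY^{\eta,t}>K\big).
$$

Multiply (18) by $\psi_x$, sum over $x$, and keep only the paths in $\mathcal S$. By (18) again, the last probability above contributes at most $\varepsilon$. Hence
$$
a\,\mathbb E\Phi\ \ge\ \mathbb E[Z\Phi]\ \ge\ \mu\,(\mathbb E\Phi-\delta-p)-\varepsilon .
$$
As $\mu\ge2a$, we get $\mathbb E\Phi\le2(\delta+p)+\varepsilon/a$. Finally, $\mathbb P(Z\le a/2)\le2\mathbb E\Phi$. ∎

### 4.2 The weight of small shocks

Define
$$
\chi(s)=\sum_{\gamma\text{ from }0}q(\gamma)\,\mathbb P(|S^\gamma|\le s).
$$
By (16), $m^2\chi(s)$ is the fraction of the mean displacement that is not carried by shocks larger than $s$. Write $\ell=\log s$.

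**Proposition 5.** *For $s\ge2$, $\ \chi(s)\le Ch\,\ell^9\sqrt s$.*

*Proof.* The function $\chi$ is nondecreasing and bounded by $m^{-2}$. We may therefore assume that $s$ is large and $s\le m^{-4}$.

Put $T=\lceil\sqrt s\rceil$ and $r=(C_1\ell T)^{1/2}$. Here $C_1$ is chosen so that a simple random walk travels farther than $r$ within $T$ steps with probability at most $s^{-4}$. Let $\mathcal N$ be the $r$-neighbourhood of $\gamma$. Let $\mathrm{cap}(\gamma)$ be the sum over $v\in\gamma$ of the probability that a simple random walk on $\mathbb Z^D$ from $v$ never returns to $\gamma$.

Appendix B proves two facts about paths from $0$. First,
$$
\sum_{|\gamma|\le k}q(\gamma)\le Ck\log k\qquad(k\ge2). \tag{25}
$$
Second, apart from a family of total weight at most $1$, the paths with $|\gamma|\le2s/\kappa$ satisfy
$$
\mathrm{cap}(\gamma)\ge c|\gamma|/\ell^2,\qquad (g\mathbf 1_{\mathcal N})(v)\le C\ell^4T\ \text{ whenever }\mathrm{dist}(v,\gamma)\le T. \tag{26}
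$$

Let $k=|\gamma|$. By (19), $|S^\gamma|\ge\sum_{v\in\gamma}(\beta_v-\alpha_v)$. If $k>2s/\kappa$, Hoeffding's inequality gives $\mathbb P(|S^\gamma|\le s)\le e^{-ck}$. By (25) these paths contribute at most $C$ to $\chi(s)$. The paths with $k\le C_2\ell^2\sqrt s$ contribute at most $C\ell^3\sqrt s$; the constant $C_2$ is fixed below.

It remains to treat a path of intermediate length satisfying (26). Condition on the disorder on $\gamma$, and apply Lemma 4 with
$$
\Omega=\Lambda\setminus\gamma,\qquad f=J\alpha,\qquad e=J(\beta-\alpha),\qquad\psi=\mathbf 1_{\mathcal N\setminus\gamma}.
$$
By (19), $|S^\gamma|\ge Z$. Let $\mathcal S$ consist of the paths in $\Omega$ that start next to $\gamma$ and have at most $T$ sites. Let $B$ be their union.

A walk with at most $T$ sites has a loop erasure with at most $T$ sites. Hence $\mu\ge\sum_{v\in\gamma}(\beta_v-\alpha_v)c_v$, where, for a simple random walk $\omega$ from $v$,
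$$
c_v=\sum_{n=1}^T\lambda^n\,\mathbb P\big(\omega_1,\dots,\omega_n\notin\gamma,\ |\omega_n-v|\le r\big)\le T .
$$
Since $T\le2m^{-2}$, we have $\lambda^T\ge c$. Therefore
$$
\sum_vc_v\ge cT\,(\mathrm{cap}(\gamma)-ks^{-4})\ge ckT/\ell^2 .
$$

The variables $\beta_v-\alpha_v$ are independent and bounded, with mean $\kappa$. By Chebyshev's inequality, $\mu\ge2a$ with $a=c'kT/\ell^2$, except with probability $C\ell^2/k$. We choose $C_2$ so that $a/2\ge s$.

By (12) and (26), $\psi\cdot H_\eta\le C\ell^4T^2$ for all $\eta\in\mathcal S$. Take $K=Ch\ell$. We have $0\le g_\Omega e\le2$, and the sets $B$ and $\mathcal N$ have size polynomial in $s$. So (10) gives $p\le s^{-2}$ and $\varepsilon\le hs^{-2}$. Lemma 4 now yields
$$
\mathbb P(|S^\gamma|\le s)\le Ch\,\ell^7\,T/k .
$$
Finally, (25) and a dyadic decomposition give $\sum_{|\gamma|\le2s/\kappa}q(\gamma)/|\gamma|\le C\ell^2$. ∎

### 4.3 Proof of Theorem 2

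The upper bound follows from (23) and Proposition 5:
$$
\rho(s)\le m^2\sum_{i\ge0}\frac{\chi(2^{i+1}s)}{2^is}\le Ch\,\ell^9\,\frac{m^2}{\sqrt s}.
$$

For the lower bound, read (23) through (16) with $e=\delta_0$. It says that $\rho(s)/m^2$ is the mean number of shocks larger than $s$ produced by the point force $t\delta_0$, $0<t\le1$. Put $X(S)=\sum_{|x|\le R}S_x$. Count each shock with $X\le Q$ with the weight $X/Q\le1$, and use (16) once more. This gives
$$
\rho(s)\ge\frac{m^2}{Q}\sum_{\gamma\in\Gamma}q(\gamma)\,\mathbb P\big(|S^\gamma|>s,\ X(S^\gamma)\le Q\big), \tag{27}
$$
where $\Gamma$ is the set of paths from $0$ that have at most $R^2$ sites and end in $\{|x|\le R\}$.

For $2\le R\le1/m$, the walks of at most $R^2/2$ steps show that $q(\Gamma)\ge c_0R^2$. Choose
$$
R^2=C_3h\ell^9\sqrt s,
$$
with $C_3$ so large that $R\ge2$ and $\chi(s)+1\le c_0R^2/2$. The range of $s$ in the theorem ensures $R\le1/m$.

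Take $K=Ch\log R$. Every shock produced by the point force is bounded by $Y=u^+(\delta_0)-u^-(0)$. By (16) and (10), and since $h\le CR^2$,
$$
\sum_{\gamma\in\Gamma}q(\gamma)\,\mathbb P\big(\max_\gamma S^\gamma>K\big)\le\sum_{|x|\le R}\mathbb E\big[Y_x;\max_{|v|\le R^2}Y_v>K\big]\le1 .
$$

When $\max_\gamma S^\gamma\le K$, (19) bounds $X(S^\gamma)$ by a nonnegative variable with mean
$$
2K\sum_{|x|\le R}H_\gamma(x)\le C_4KR^4 .
$$
Take $Q=4C_4KR^4$. By Markov's inequality, this variable exceeds $Q$ with probability at most $1/4$. The sum in (27) is therefore at least $\frac34q(\Gamma)-\chi(s)-1\ge c_0R^2/4$. Hence
$$
\rho(s)\ge\frac{cm^2}{KR^2}\ge\frac{c\,m^2}{h^2\,\ell^9\,(\log R)\,\sqrt s}.
$$
Since $h$, $\ell$ and $\log R$ are all at most $C\ell_*$, this proves (6). ∎

## 5. Physical interpretation

### 5.1 The role of the single-site problem

In [1], shocks were explained through a toy model with one degree of freedom, equivalent to Burgers' equation. The gaps of $\mathcal A_x$ are the shocks of that model. Inequality (19) shows how they enter the full problem. Every site of the path must jump across its own gap, and elasticity transmits these jumps, on average, as a harmonic function.

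The volume $\mathcal V$ that is dragged along is, by Wilson's algorithm [17], the mean size of the tree containing the origin in the random spanning forest with root weight $m^2$. The special role of $D=4$ thus comes from the intersection of two random walks.

### 5.2 Wells and shocks

Let $p_0=\mathbb P(\alpha_x=\beta_x)<1$. By (19), $\mathbb P(S^\gamma=0)\le p_0^{|\gamma|}$. The fraction of the mean displacement that is continuous is therefore at most
$$
m^2\sum_xg(0,x)\,p_0^{|x|}\le Cm^2g(0,0).
$$
This vanishes as $m\to0$ with $mL\ge1$, in every dimension. In this averaged sense, $\hat V$ has the bare curvature $m^2L^D$ between shocks, as in the picture of parabolic wells.

For $D\ge4$, Theorem 2 shows that the wells are separated by shocks on all scales, and gives the frequency of each scale.

### 5.3 The largest shocks

Let $w\downarrow0$ in (18). Then $Y^{\gamma,t}$ decreases to $S^\gamma$, and we recover the relation of [7]:
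$$
-\Delta'(0^+)=\tfrac12m^4\bar S,\qquad \bar S=L^{-D}\,\mathbb E\sum_{0<w\le1}|S(w)|^2 .
$$
Here $\bar S$ is the mean shock size, weighted by displacement. Theorem 1 gives, for $mL\ge1$:

| | lower bound on $\bar S$ | upper bound on $\bar S$ |
|---|---|---|
| $D\ge5$ | $c\,m^{-4}$ | $C\,m^{-4}(\log\frac1m)^{1/4}$ |
| $D=4$ | $c\,m^{-4}(\log\frac1m)^{-1}$ | $C\,m^{-4}(\log\frac1m)^{5/4}$ |
| $D\le3$ | $c\,m^{-D}$ | $C\,m^{-D-\epsilon/4}(\log\frac1m)^{1/4}$ |

Since $\rho(s)\le\bar S/s^2$, the power law (6) ends at $s\approx m^{-4}$, up to logarithms. For $D\ge5$ the slope of the cusp stays bounded away from zero as $m\to0$, even for very weak disorder.

## 6. Discussion and Perspectives

We have proved, for the finite dimensional model with $N=1$, the linear cusp argued for in [1]. For $D\ge4$ we have proved the exponent and the cutoff predicted in [7], up to logarithmic factors. No small parameter is used.

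For $D\le3$ the cusp is established, but our two bounds on its slope involve different powers of $m$. The FRG predicts $\bar S\sim m^{-D-\zeta}$, with $\zeta\simeq0.208\,\epsilon$ for short range disorder and $\zeta=0$ for periodic disorder [7]. Our bounds confine this exponent to $[0,\epsilon/4]$. They cover both classes, so a sharper lower bound should have to use the decay of $R_0$.

The logarithms in (5) and (6) are not expected to be optimal, and we have not obtained the full scaling function of [7]. At weak disorder $\kappa$ is very small, because it comes from rare single sites, so our constants do not reflect the Larkin length. Finally, the proof relies on the ordering of ground states, and an extension to $N>1$ would need a substitute for it.

## Appendix A. Proof of Eq. (10)

We adapt the localisation argument of [9] to a massive system in an arbitrary domain. By (9) we may take $f=0$. For $\varphi\in\mathbb R^\Omega$, $\varphi\neq0$, let
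$$
\mathcal E(\varphi)=\min_u\Big[\tfrac12u\cdot A_\Omega u+\sum_zV_z(u_z+\varphi_z)\Big],\qquad Q=\varphi\cdot A_\Omega\varphi,\qquad n=|\mathrm{supp}\,\varphi| .
$$
Let $u$ be any minimiser for $\varphi=0$, and suppose $|u\cdot A_\Omega\varphi|\ge a$. The trial states $u\mp a\varphi/Q$ show that one of $\mathcal E(\pm a\varphi/Q)$ is at most $\mathcal E(0)-a^2/2Q$.

Condition on the disorder outside $\mathrm{supp}\,\varphi$. These three energies then have the same law. Each is the infimum of a Gaussian process of variance $nR_0(0)$. Gaussian concentration gives
$$
\mathbb P(|u\cdot A_\Omega\varphi|\ge a)\le C\exp(-ca^4/Q^2n).
$$
In the Orlicz norm $\|X\|=\inf\{b>0:\mathbb Ee^{(X/b)^4}\le2\}$, this implies $\|u\cdot A_\Omega\varphi\|\le CQ^{1/2}n^{1/4}$.

Let $G=g_\Omega(\cdot,z)$, so that $u_z=u\cdot A_\Omega G$. Write $G=\sum_t\varphi_t$, where $t$ runs over the powers of $2$ and $\varphi_t=\min((G-t)_+,t)$. Both $\varphi_t$ and $G-\varphi_t$ are nonnegative nondecreasing functions of $G$, so $\varphi_t\cdot A_\Omega(G-\varphi_t)\ge0$. Thus
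$$
\varphi_t\cdot A_\Omega\varphi_t\le\varphi_t\cdot A_\Omega G=\varphi_t(z)\le t .
$$
Since $g_\Omega\le g$, we obtain
$$
\|u_z\|\le C\sum_tt^{1/2}\,n(t)^{1/4},\qquad n(t)=\#\{v:g(v,z)>t\}.
$$

We always have $n(t)\le1/(m^2t)$, so the sum is finite for every $L$. Now assume $mL\ge1$.

- For $D\ge3$ we have $g(v,z)\le C(1+|v-z|)^{2-D}$. Hence $n(t)\le Ct^{-D/(D-2)}$, and $n(t)=0$ for $t>C$. For $D\ge5$ the sum is therefore bounded.
- For $D=4$ each term is at most $C\min(1,(t/m^2)^{1/4})$. The sum is at most $C\log(1/m)$.
- For $D\le3$ we have $n(t)\le Cm^{2D-6}t^{-3}$. For $D=3$ this is the bound above. For $D\le2$ it follows from $\sum_vg(v,z)^3\le Cm^{2D-6}$, a consequence of the Hausdorff–Young inequality. Splitting the sum at $t=m^{D-2}$ gives $Cm^{(D-4)/4}$.

In each case $\|u_z\|\le Ch$, which proves (10).

## Appendix B. Proof of Eqs. (25) and (26)

Given the loop erasure $\gamma$, the erased closed walks are independent, by the factorisation (11). The probability that one of them has length $j\ge1$ is at most $\lambda^j$ times the $j$-step return probability on the torus. For $D\ge4$ and $mL\ge1$ this is at most $Cj^{-2}$. (A similar control of erased loops is used in [18].)

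Suppose $|\gamma|\le k$, with $k\ge2$. With probability at least $3/4$, none of these closed walks is longer than $Ck$. The mean total length of those not longer than $Ck$ is at most $Ck\log k$. So with probability at least $1/2$ the whole walk has at most $n_k=\lceil Ck\log k\rceil$ steps. Since $2/d\le1$,
$$
q(\gamma)\le\sum_{j=0}^{n_k}\mathbb P\big(\omega[0,j]\text{ has loop erasure }\gamma\big), \tag{28}
$$
where $\omega$ is a simple random walk from $0$. Summing over $\gamma$ gives (25).

For (26), take $k=\lceil2s/\kappa\rceil$ and $n=n_k$. As $s\le m^{-4}$ and $L$ is large, we may work in $\mathbb Z^D$. Call $\omega[0,n]$ regular if:

1. it spends at most $C\ell b^2$ steps in every ball of radius $b\ge1$;
2. $|\omega_i-\omega_j|\le r$ whenever $|i-j|\le T$.

The time spent in a ball of radius $b$ has mean at most $Cb^2$ from any starting point. By the Markov property it has an exponential tail on that scale. Only polynomially many balls need be considered. A union bound and the choice of $r$ then show that $\omega[0,n]$ is irregular with probability at most $1/(n+1)$. By (28), the paths with $|\gamma|\le k$ that are not contained in a regular walk have total weight at most $1$.

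Let $\gamma$ be contained in a regular walk, and let $G_0$ be the Green function of simple random walk on $\mathbb Z^D$. Summing property 1 over at most $C\ell$ dyadic shells gives
$$
\sum_{v'\in\gamma}G_0(v',v)\le C\ell^2\qquad(v\in\gamma).
$$
The last exit decomposition gives, for each $v'\in\gamma$,
$$
\sum_{v\in\gamma}G_0(v',v)\,\mathbb P_v(\text{no return to }\gamma)=1 .
$$
Summing over $v'$ yields $|\gamma|\le C\ell^2\,\mathrm{cap}(\gamma)$.

By property 2, every point of $\mathcal N$ is within $2r$ of $\omega_j$ for at least $T$ values of $j$. By property 1, a ball of radius $b\ge r$ therefore contains at most $C\ell r^Db^2/T$ points of $\mathcal N$. For $v$ within distance $T$ of $\gamma$, we sum over dyadic radii $r\le b\le Cn$ and use $D\ge4$:
$$
(g\mathbf 1_{\mathcal N})(v)\le Cr^2+C\sum_bb^{2-D}\,\frac{\ell\,r^Db^2}{T}\le\frac{C\ell^2r^4}{T}\le C\ell^4T .
$$
This proves (26).
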